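\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SK}{\mathrm{SK}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spz}{\operatorname{sp}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\oT}{\overline{T}}

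\title{Zero-cycles on toric varieties over function fields of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth compactification of a torus $T$ over an iterated Laurent series field $F$ over $\C$. We show that the $R$-equivalence classes of $p$-power order in $T(F)$ are linearly independent in $\CH_0(X)/p$. When $T$ is split by an extension of degree $p^2$ this identifies $A_0(X)$ with the augmentation ideal of $\Fp[T(F)/R]$. Over $\C(x,y)$ we obtain tori with $T(F)/R\cong\Z/p$ and $A_0(X)\cong(\Z/p)^{p-1}$. Thus $T(F)/R$ and $A_0(X)$, which agree in dimension at most three by a theorem of Merkurjev, can differ over the function field of every complex surface. The extra zero-cycles are invisible to the Brauer group. We prove similar results for norm one groups of division algebras.
\end{abstract}

\setcounter{section}{-1}
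\section{Introduction}

Let $T$ be a torus over a field $F$, let $X$ be a smooth compactification of $T$, and let $A_0(X)$ be the Chow group of zero-cycles of degree zero on $X$. Sending $t$ to $[t]-[1]$ defines a map
\[\varphi:T(F)/R\longrightarrow A_0(X).\]
In \cite{CTS} Colliot-Th\'el\`ene and Sansuc construct a homomorphism $\rho$ in the opposite direction with $\rho\circ\varphi=\mathrm{id}$. Merkurjev proves in \cite{Merkurjev} that $\varphi$ is an isomorphism over any field when $\dim T\le 3$. The relation between the two groups in higher dimension is raised in \cite{CT} section 4, and it is singled out in the survey \cite{Kunyavskii} section 3 as the leading question about $R$-equivalence on tori.

We study this question over fields of cohomological dimension two, such as $\C(x,y)$ and $\C((x))((y))$. Linear groups over these fields behave in many respects as they do over global and local fields (\cite{CTGP}). The usual invariants of zero-cycles give no hint that $\varphi$ might fail to be an isomorphism here. Normalized Brauer classes are additive on $T(F)$, and a cup product of two of them, which need not be additive, takes its values in a group which is zero. We show that $A_0(X)$ is nevertheless in general much larger than $T(F)/R$, and we compute it in the first nontrivial case.

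The main result of section \ref{sec:one}, Theorem \ref{main}, supplies the invariant that we need. Let a finite abelian $p$-group $A$ act on a projective variety $Y$, and twist $Y$ by the Kummer torsor over an iterated Laurent series field. A zero-cycle on the twist specializes to an $A$-invariant zero-cycle on $Y$. We sort the fixed points of $A$ into classes, joining two of them when they lie on a curve fixed pointwise by a subgroup with cyclic quotient. The theorem says that the multiplicity of \emph{each class separately} is invariant modulo $p$ under rational equivalence. Three consequences are given in section \ref{sec:two}.

The first is Theorem \ref{independent}. For any torus over an iterated Laurent series field, the $R$-equivalence classes of $p$-power order are linearly independent in $\CH_0(X)/p$. Over these fields $\varphi$ therefore fails to be additive, and fails to be surjective, as soon as $T(F)/R$ has more than two elements (Corollary \ref{notadditive}).

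The second is Theorem \ref{exact}. If the torus is split by an extension of degree $p^2$, then $A_0(X)$ is the augmentation ideal of the group algebra $\Fp[T(F)/R]$. So the dimension of $A_0(X)$ over $\Fp$ is exponential in that of $T(F)/R$.

The third, Theorem \ref{division}, concerns $\SL_1(D)$ for a generic tensor product $D$ of $r$ symbol algebras of degree $p$. Its group of $R$-equivalence classes is cyclic, while $A_0$ of a smooth compactification needs at least $p^{r-1}-1$ generators.

Finally, in section \ref{sec:three} we pass to function fields over an algebraically closed field of characteristic zero. We show in Corollary \ref{dichotomy} that $\varphi$ is bijective for all tori over such a field if and only if its transcendence degree is at most one. Theorem \ref{plane} carries the computation of $A_0(X)$ over to the rational function field in two variables. Examples \ref{ex1} and \ref{ex2} give explicit tori, the smallest of dimension five. We do not decide whether Merkurjev's theorem holds in dimension four, and for larger splitting groups we obtain only a lower bound for $A_0(X)$.

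Several of our tools are adapted from earlier work. Passing from points of a twist over Laurent series to fixed points of an abelian group is the method of \cite{RY} and its appendix, and counting fixed points modulo $p$ is a standard device (see for example \cite{Haution}). Invariant cycles modulo divisors of eigenfunctions appear in \cite{FMSS}, following Hirschowitz. Our specialization map is an equivariant form of the one in \cite{Fulton} 20.3. The role played by subgroups with cyclic quotient is parallel to that of the one-skeleton in the Chang--Skjelbred lemma \cite{CS}.

\subsection{Definitions and notations}
Throughout, $k$ is an algebraically closed field of characteristic zero, all fields contain $k$, and $p$ is a prime. We write $k_n=k((x_1))\cdots((x_n))$. Its absolute Galois group is $\widehat{\Z}^{\,n}$. Every finite extension of $k_n$ is $k$-isomorphic to $k_n$, and is contained in the field obtained by adjoining $N$-th roots of $x_1,\ldots,x_n$ for some $N$. If the degree of the extension is a power of $p$ we may take $N$ to be a power of $p$.

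Let $F$ be $k_n$ or $k(x_1,\ldots,x_n)$. Put $K=F(\tau_1,\ldots,\tau_n)$ with $\tau_i^N=x_i$, and let $A=\mu_N^{\,n}$ be the Galois group of $K/F$. If $A$ acts on a quasi-projective $k$-variety $Y$, not necessarily faithfully, the {\bf twist} of $Y$ is the $F$-variety $Y^\sharp=Y_K/A$, where $A$ acts diagonally. For a subgroup $B\subseteq A$ we write $Y^B$ for the set of $k$-points fixed by $B$. Each $y\in Y^A$ gives an $F$-point of $Y^\sharp$, which we again call $y$.

Let $G$ be a connected linear algebraic group over a field $F$. An element $g\in G(F)$ is {\bf $R$-trivial} if some rational map $\mathbb{A}^1\dashrightarrow G$ is defined at $0$ and $1$ and takes the values $1$ and $g$ there. These elements form a normal subgroup, with quotient $G(F)/R$. A {\bf smooth compactification} of $G$ is a smooth projective variety $X$ containing $G$ as a dense open subset. Points which are $R$-equivalent have the same class in $\CH_0(X)$, so $\varphi(g)=[g]-[1]$ defines a map $G(F)/R\to A_0(X)$.

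\begin{lemma}\label{moving}
Let $U$ be a dense open subset of a smooth projective $F$-variety $X$.
\begin{enumerate}
\item $\CH_0(X)$ is generated by the closed points of $U$.
\item If $h:U\to Z$ is a morphism to a projective $F$-variety, there is a homomorphism $\CH_0(X)\to\CH_0(Z)$ which agrees with $h_*$ on cycles supported in $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part 1 is the moving lemma of \cite{CT} p.~599. For part 2 let $X'\subset X\times Z$ be the closure of the graph of $h$. As $X$ is smooth there is a pull-back $\CH_0(X)\to\CH_0(X')$ (\cite{Fulton} 8.1). On cycles supported in $U$ it is the obvious map, because $X'\to X$ is an isomorphism over $U$. Compose it with the push-forward to $Z$.
\end{proof}

It follows that $A_0(X)$ and $\varphi$ do not depend on the choice of $X$. Suppose $Q$ is a closed point of $G$ with residue field $F'$, and that the corresponding element of $G(F')$ is $R$-equivalent to some $g\in G(F)$. Pushing forward from $X_{F'}$ gives
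\begin{equation}\label{closedpoint}
[Q]=[F':F]\cdot[g]\quad\text{in }\CH_0(X).
\end{equation}
In particular $A_0(X)=0$ if $G(F')/R$ is trivial for all finite extensions $F'/F$.

\begin{theorem}[\cite{CTS} sections 4 and 5]\label{cts}
Let $T$ be an $F$-torus with smooth compactification $X$, and let $S$ be the torus whose character lattice is the geometric Picard group of $X$.
\begin{enumerate}
\item $T(F)/R\cong H^1(F,S)$.
\item If $T$ is split by a cyclic extension then $T(F)/R$ is trivial.
\item There is a homomorphism $\rho:A_0(X)\to T(F)/R$ with $\rho\circ\varphi=\mathrm{id}$.
\end{enumerate}
\end{theorem}

By part 2 and \eqref{closedpoint}, $A_0(X)=0$ whenever $T$ is split by a cyclic extension.

\section{Zero-cycles on twisted varieties}\label{sec:one}
In this section $F=k_n$ and $Y$ is a projective $k$-variety, possibly singular, with an action of $A=\mu_N^{\,n}$. We first carry zero-cycles from $Y^\sharp$ down to $Y$ and then count fixed points. The main result is Theorem \ref{main}.

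\subsection{Specialization of invariant cycles}
For $0\le i\le n$ set $K_i=k((\tau_1))\cdots((\tau_i))$, so that $K_0=k$ and $K_n=K$. The group $A$ acts on $K_i$ by multiplying the $\tau_j$ by roots of unity, and it acts diagonally on the scheme $Y_{K_i}$. For $E=K_i$ let $Z_0(Y_E)$ be the group of zero-cycles and put
\[W(Y_E)=\bigoplus_C E(C)^*/k^*,\]
where $C$ runs over the integral closed curves in $Y_E$. We write $(C,f)$ for the element given by $f\in E(C)^*$. Taking divisors gives an $A$-equivariant map $\dv:W(Y_E)\to Z_0(Y_E)$. Define
\[\cC(Y_E)=Z_0(Y_E)^A\big/\dv\big(W(Y_E)^A\big).\]
We work modulo $k^*$ so that the choice of a uniformizer in the next lemma does not disturb the action of $A$.

\begin{lemma}\label{special}
Let $E=K_i$ and $E_0=K_{i-1}$. There are $A$-equivariant homomorphisms
\[\spz:Z_0(Y_E)\to Z_0(Y_{E_0}),\qquad \spz:W(Y_E)\to W(Y_{E_0})\]
which commute with $\dv$. The first sends each $k$-point of $Y$ to itself.
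\end{lemma}
\begin{proof}
Put $\tau=\tau_i$ and $\cO=E_0[[\tau]]$. Let $P$ be a closed point of $Y_E$. Its closure in $Y_\cO$ is finite over the complete ring $\cO$, so it meets the special fiber in a single point $\overline P$. Set
\[\spz(P)=\frac{[E(P):E]}{[E_0(\overline P):E_0]}\;\overline P .\]
This is the divisor of $\tau$ on the closure of $P$, and the resulting map on $Z_0$ is equivariant.

Now let $C\subset Y_E$ be an integral curve and $f\in E(C)^*$. Let $S$ be the normalization of the closure of $C$ in $Y_\cO$. It is an excellent normal scheme of dimension two, finite over $Y_\cO$. For a prime divisor $D$ on $S$, with valuation $v_D$ and function field $\kappa(D)$, consider the tame symbol
\[\partial_D=(-1)^{v_D(f)v_D(\tau)}\,f^{v_D(\tau)}\,\tau^{-v_D(f)}\big|_D\ \in\kappa(D)^*.\]
If $D$ lies in the special fiber, it is finite over a curve $D'\subset Y_{E_0}$. Define
\[\spz(C,f)=\sum_{D\text{ vertical}}\big(D',\,N_{\kappa(D)/\kappa(D')}(\partial_D)\big).\]
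Multiplying $f$ or $\tau$ by an element of $k^*$ multiplies each $\partial_D$ by an element of $k^*$. So this map is well defined on $W(Y_E)$, and it is equivariant because $A$ multiplies $\tau$ by roots of unity.

It remains to compare divisors. On an excellent scheme the tame symbol followed by the divisor map is zero (\cite{Kato} Proposition 1), so $\sum_D\dv_D(\partial_D)=0$, the sum being over all prime divisors of $S$. A horizontal $D$ is the closure of a closed point $Q$ of the normalization of $C$, and for it $\partial_D=\tau^{-v_Q(f)}$. Therefore
\[\sum_{D\text{ vertical}}\dv_D(\partial_D)=\sum_Q v_Q(f)\,\dv_{\overline{\{Q\}}}(\tau).\]
Push this forward to $Y_{E_0}$. The left side becomes $\dv(\spz(C,f))$. If $P\in Y_E$ is the image of $Q$, then $\dv_{\overline{\{Q\}}}(\tau)$ is supported at one point and has degree $[E(Q):E]$ over $E_0$. Its image is thus $[E(Q):E(P)]\,\spz(P)$. Hence the right side becomes $\spz(\dv(C,f))$.
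\end{proof}

\begin{proposition}\label{down}
There is a homomorphism $\CH_0(Y^\sharp)\to\cC(Y)$ which sends $[y]$ to the class of $y$ for every $y\in Y^A$.
\end{proposition}
\begin{proof}
The map $\pi:Y_K\to Y^\sharp$ is an \'etale $A$-cover, so $\pi^*$ takes zero-cycles to invariant zero-cycles. Let $C\subset Y^\sharp$ be an integral curve and $f\in F(C)^*$. Then $\pi^{-1}(C)$ is reduced. If $C_j$ are its components, then $\sum_j(C_j,\pi^*f)$ is an invariant element of $W(Y_K)$ with divisor $\pi^*\dv(f)$. So $\pi^*$ induces a map $\CH_0(Y^\sharp)\to\cC(Y_K)$. Follow it by the maps $\cC(Y_{K_i})\to\cC(Y_{K_{i-1}})$ induced by Lemma \ref{special}, for $i=n,\ldots,1$.
\end{proof}

\subsection{Counting fixed points}
For the rest of this section $N$ is a power of $p$, so that $A$ is a $p$-group.

\begin{definition}
Two points of $Y^A$ are {\bf linked} if they lie on an irreducible curve in $Y$ which is fixed pointwise by a subgroup $B\subseteq A$ with $A/B$ cyclic. We write $\Pi(Y)$ for the quotient of $Y^A$ by the equivalence relation that this generates, and $\Fp[\Pi(Y)]$ for the vector space with basis $\Pi(Y)$.
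\end{definition}

For $z=\sum_y m_y\,y\in Z_0(Y)$ and a class $c\in\Pi(Y)$ put
\[\nu_c(z)=\sum_{y\in c}m_y\ \in\Fp.\]

\begin{lemma}\label{count}
For every $c\in\Pi(Y)$ and $w\in W(Y)^A$ we have $\nu_c(\dv w)=0$.
\end{lemma}
\begin{proof}
We may assume that $w$ is supported on the orbit of a single curve $C$. Let $A_C$ be the stabilizer of $C$ and let $f$ represent the $C$-component of $w$. Then $\dv w=\sum_{a\in A/A_C}a\cdot\dv(C,f)$. All the summands have the same multiplicity at any point of $Y^A$. Hence $\nu_c(\dv w)=[A:A_C]\,\nu_c(\dv(C,f))$, which is zero unless $A_C=A$.

Suppose then that $C$ is $A$-stable, and let $g:\widetilde C\to Y$ be its normalization. Since $f$ is invariant up to constants, its divisor on $\widetilde C$ is invariant. A point of $\widetilde C$ that is not fixed has an orbit of size divisible by $p$. The order of $f$ is constant on this orbit, and if one point of the orbit maps to $y\in Y^A$ then all of them do. Modulo $p$ we therefore have
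\begin{equation}\label{twosums}
\nu_c(\dv w)=\sum_{Q\in\widetilde C^A,\ g(Q)\in c}v_Q(f)
\qquad\text{and}\qquad
\sum_{Q\in\widetilde C^A}v_Q(f)=\deg\dv(f)=0.
\end{equation}
If $\widetilde C^A$ is empty we are done. Otherwise let $B$ be the kernel of the action of $A$ on $\widetilde C$. The group $A/B$ acts faithfully on the tangent line at a fixed point, so it is cyclic. As $B$ fixes $C$ pointwise, all the points $g(Q)$ with $Q\in\widetilde C^A$ lie in one class $c_0$. The first sum in \eqref{twosums} is then empty for $c\ne c_0$, and equals the second sum for $c=c_0$.
\end{proof}

\begin{theorem}\label{main}
Let $N$ be a power of $p$ and let $A=\mu_N^{\,n}$ act on a projective $k$-variety $Y$. Let $Y^\sharp$ be the twist of $Y$ over $k_n$. Then there is a homomorphism
\[\nu:\CH_0(Y^\sharp)\longrightarrow\Fp[\Pi(Y)]\]
which sends $[y]$ to the class of $y$ for every $y\in Y^A$.
\end{theorem}
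\begin{proof}
By Lemma \ref{count} the formula $z\mapsto\sum_c\nu_c(z)\,c$ defines a homomorphism on $\cC(Y)$. Compose it with the map of Proposition \ref{down}.
\end{proof}

We will use the theorem in the following form. Let $G$ be a connected linear algebraic group over $k$ on which $A$ acts by group automorphisms. Define
\begin{equation}\label{H}
H(G)=\big\langle\, G^A\cap (G^B)^\circ\ :\ B\subseteq A,\ A/B\text{ cyclic}\,\big\rangle\ \subseteq G^A,
\end{equation}
where $(G^B)^\circ$ is the identity component.

\begin{proposition}\label{groups}
Assume that $G$ is a dense open $A$-stable subset of a projective $A$-variety $Y$ with $Y^A\subset G$. Let $X$ be a smooth compactification of $G^\sharp$ over $k_n$. Then there is a homomorphism $\nu:\CH_0(X)\to\Fp[G^A/H(G)]$ with $\nu[g]=gH(G)$ for all $g\in G^A$.
\end{proposition}
\begin{proof}
Let $g,g'\in Y^A=G^A$ be linked by a curve $C$ and a subgroup $B$. Then $C\cap G$ is an irreducible subset of $G^B$ containing both points, so $g^{-1}g'\in G^A\cap(G^B)^\circ$. We thus have a map $\Pi(Y)\to G^A/H(G)$. Now combine Theorem \ref{main} with the homomorphism $\CH_0(X)\to\CH_0(Y^\sharp)$ of Lemma \ref{moving}(2).
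\end{proof}

\section{Corollaries of Theorem \ref{main}}\label{sec:two}

\subsection{Linear independence of $R$-equivalence classes}
An $F$-torus $T$ split by $K$ is the twist of the $k$-torus $\oT=L\otimes k^*$, where $L$ is the cocharacter lattice of $T$ with its action of $A$. The torus $T$ is anisotropic exactly when $L^A=0$. In that case $\oT^A$ is a finite group.

\begin{lemma}\label{aniso}
Let $F$ be $k_n$ or $k(x_1,\ldots,x_n)$ and let $T=\oT^\sharp$ be an anisotropic torus.
\begin{enumerate}
\item $\oT$ has an $A$-equivariant projective compactification $Y$ with $Y^A\subset\oT$.
\item The elements of $H(\oT)$ are $R$-trivial in $T(F)$.
\item If $F=k_n$, every $R$-equivalence class of $T(F)$ meets $\oT^A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a finite $A$-stable set $\Sigma$ of generators of the character group. It gives a closed embedding $\oT\subset\Gm^\Sigma$. Let $Y$ be the closure of $\oT$ in $(\PP^1)^\Sigma$, on which $A$ acts by permuting the factors. Suppose a coordinate $\chi\in\Sigma$ vanishes at $y\in Y^A$. Then so does $a\chi$ for every $a\in A$. But $\prod_a a\chi$ is an invariant character, so it is identically $1$, a contradiction. In the same way no coordinate has a pole at $y$. This proves part 1.

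If $A/B$ is cyclic, then $(\oT^B)^\circ$ is an $A$-stable subtorus on which $B$ acts trivially. Its twist is split by a cyclic extension, so part 2 follows from Theorem \ref{cts}(2).

For part 3 let $v:K^*\to\Z^n$ be the standard Henselian valuation, which is $A$-invariant and has residue field $k$. Its group of units is $k^*\times U$, where the group $U$ of principal units is uniquely divisible. Let $t\in T(F)=(L\otimes K^*)^A$. Then $v(t)$ lies in $(L\otimes\Z^n)^A=0$, so $t=t_0u$ with $t_0\in\oT^A$ and $u\in(L\otimes U)^A$. We may write $u=w^{|A|}=N_{K/F}(w)$ with $w\in(L\otimes U)^A$. So $u$ is the image of an $F$-point of the rational torus $R_{K/F}(T_K)$, and is therefore $R$-trivial.
\end{proof}

Let $T$ now be any torus over a field $F$, with maximal split subtorus $T_s$. The quotient $T'=T/T_s$ is anisotropic. By Hilbert's Theorem 90 the map $T\to T'$ is surjective on $F$-points, and also on points with values in the semilocal ring of $\mathbb{A}^1$ at $0$ and $1$. Since the elements of $T_s(F)$ are $R$-trivial, we get
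\begin{equation}\label{quotient}
T(F)/R\cong T'(F)/R .
\end{equation}
With Lemma \ref{aniso}(3) this shows that $T(k_n)/R$ is finite.

\begin{theorem}\label{independent}
Let $T$ be a torus over $F=k_n$ with smooth compactification $X$, and let $P$ be the $p$-primary component of $T(F)/R$. Then the classes $[t]$, $t\in P$, are linearly independent in $\CH_0(X)/p$. If $T$ is anisotropic and $N$ is a power of $p$, with $T$ split by $K$, then $T(F)/R\cong\oT^A/H(\oT)$.
\end{theorem}
\begin{proof}
Assume first that $T$ is anisotropic and split by $K$, with $N$ a power of $p$. By Lemma \ref{aniso} the map $\oT^A/H(\oT)\to T(F)/R$ is well defined and surjective, and Proposition \ref{groups} applies. Elements of $\oT^A$ which are $R$-equivalent have the same class in $\CH_0(X)$, hence the same image under $\nu$. So the map is bijective, and $\nu$ sends distinct $R$-equivalence classes to distinct basis vectors. This proves both statements in this case.

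In general let $F'$ be the fixed field of the Sylow $p$-subgroup of the Galois group of a splitting field of $T$. Restriction followed by the norm is multiplication by $[F':F]$ on $T(F)/R$, so $P$ injects into $T(F')/R$. Linear independence over $F'$ implies it over $F$. As $F'\cong k_n$, we may assume that $T$ is split by an extension of $p$-power degree. Let $X'$ be a smooth compactification of $T'=T/T_s$. By Lemma \ref{moving}(2) the quotient map induces a homomorphism $\CH_0(X)\to\CH_0(X')$. By \eqref{quotient} we are reduced to the first case.
\end{proof}

\begin{corollary}\label{notadditive}
Let $T$ be a torus over $F=k_n$ with $|T(F)/R|\ge 3$. Then $\varphi$ is neither a homomorphism nor surjective, and $\rho$ is not injective.
\end{corollary}
\begin{proof}
Some primary component $P$ has at least three elements. Choose distinct nontrivial $s,t\in P$. The class $s$ is different from $st$, $t$ and $1$, so Theorem \ref{independent} gives
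\[\varphi(st)-\varphi(s)-\varphi(t)=[st]-[s]-[t]+[1]\ne0.\]
This cycle lies in the kernel of $\rho$. If $\varphi$ were surjective it would be inverse to $\rho$, and $\rho$ would be injective.
\end{proof}

\subsection{Tori split in degree $p^2$}
For a finite group $P$ let $I_p[P]$ be the augmentation ideal of $\Fp[P]$. It has dimension $|P|-1$. Tori split by a cyclic extension have $A_0(X)=0$, so the next theorem treats the smallest splitting groups for which $A_0(X)$ can be nonzero.

\begin{theorem}\label{exact}
Let $T$ be a torus over $F=k_n$ which is split by an extension of degree $p^2$, and let $X$ be a smooth compactification. Then $t-1\mapsto[t]-[1]$ defines an isomorphism
\[I_p[T(F)/R]\ \cong\ A_0(X).\]
\end{theorem}
\begin{proof}
Let $M$ be the given splitting field and $\Gamma$ its Galois group. Over a subfield of $M$ of degree $p$ the torus is split by a cyclic extension. By a transfer argument $A_0(X)$ and $T(F)/R$ are therefore killed by $p$. So the map is well defined, and it is injective by Theorem \ref{independent}.

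For surjectivity, by Lemma \ref{moving}(1) and \eqref{closedpoint}, it is enough to show that $T(F)/R\to T(F')/R$ is onto for every finite extension $F'/F$. Let $\Gamma'\subseteq\Gamma$ be the Galois group of $MF'/F'$. If $\Gamma'\ne\Gamma$, then $\Gamma'$ is cyclic and $T(F')/R$ is trivial. If $\Gamma'=\Gamma$, then $T'=T/T_s$ remains anisotropic over $F'$, and by \eqref{quotient} we may replace $T$ by $T'$. Lemma \ref{aniso}(3), applied over $F'\cong k_n$, shows that every class in $T(F')/R$ contains a point of finite order. The points of finite order in $T(F')$ are the elements of finite order in $\oT^{\Gamma'}=\oT^{\Gamma}$, and these belong to $T(F)$.
\end{proof}

\subsection{Norm one groups of division algebras}
Let $\omega\in k$ be a primitive $p$-th root of unity. Over $F=k_{2r}$ consider the totally ramified division algebra
\[D=(x_1,x_2)_\omega\otimes\cdots\otimes(x_{2r-1},x_{2r})_\omega\]
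of degree $p^r$. We use three known facts. For any central simple algebra $D'$ the group of $R$-equivalence classes of $\SL_1(D')$ is $\SK_1(D')$ (\cite{Voskresenskii} 18.2). This group is trivial when the index is $1$ or a prime, by Wang's theorem. For a totally ramified division algebra over $k_n$ of degree $d$, whose relative value group has exponent $e$, it is $\mu_d/\mu_e$ (see \cite{HW} Corollary 3.6 and Theorem 4.8). Thus $\SL_1(D)(F)/R=\mu_{p^r}/\mu_p$ is cyclic.

\begin{theorem}\label{division}
Let $X$ be a smooth compactification of $\SL_1(D)$. The elements of $\SK_1(D)$ are linearly independent in $\CH_0(X)/p$, so $A_0(X)$ needs at least $p^{r-1}-1$ generators. If $r=2$ then $A_0(X)\cong(\Z/p)^{p-1}$.
\end{theorem}
\begin{proof}
Let $M$ be the $k$-algebra generated by $u_1,\ldots,u_{2r}$, where $u_i^p=1$, $u_{2i-1}u_{2i}=\omega u_{2i}u_{2i-1}$, and all other pairs commute. It is a matrix algebra of degree $p^r$. Let $A=\mu_p^{\,2r}$ act on $u_i$ by the inverse of the character by which it acts on $\tau_i$. Then $(M\otimes_k K)^A$ is generated over $F$ by the elements $u_i\otimes\tau_i$ and is isomorphic to $D$. So $\SL_1(D)=G^\sharp$ with $G=\SL_1(M)$.

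Let $Y$ be the closure of $G$ in $\PP(M\oplus k)$. Its points at infinity are lines spanned by singular elements of $M$. The eigenvectors of $A$ in $M$ are the nonzero multiples of monomials in the $u_i$, and these are invertible. Hence $Y^A\subset G$. Clearly $G^A=\mu_{p^r}$.

If $B\subset A$ has index $p$, then $M^B=k[u]$ for a nonscalar monomial $u$. Some other monomial conjugates $u$ to $\omega u$, so the $p$ eigenvalues of $u$ all have multiplicity $p^{r-1}$. Thus
\[G^B=\{(z_1,\ldots,z_p)\in (k^*)^p:(z_1\cdots z_p)^{p^{r-1}}=1\}.\]
Its identity component is given by $z_1\cdots z_p=1$, and meets the scalars in $\mu_p$. Therefore $H(G)=\mu_p$, and Proposition \ref{groups} gives the linear independence.

Let $r=2$ and let $F'/F$ be finite. If $D_{F'}$ is not a division algebra then $\SK_1(D_{F'})$ is trivial. If it is a division algebra then $\SK_1(D_{F'})$ is generated by $\mu_{p^2}\subset F$. By Lemma \ref{moving}(1) and \eqref{closedpoint}, $A_0(X)$ is generated by the elements $\varphi(g)$ with $g\in\SK_1(D)\cong\Z/p$. These die over $F(\tau_1)$, so they are killed by $p$. By the first part the $p-1$ nontrivial ones form a basis.
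\end{proof}

\section{Function fields}\label{sec:three}
The cycles found above are combinations of points with coordinates in $k$. They are therefore defined over much smaller fields than $k_n$. In this section we draw the consequences for function fields and give examples.

\subsection{The kernel of $\rho$}
Let $q$ be a power of $p$ and let $F$ be any field with $k(x_1,x_2)\subseteq F\subseteq k_n$, where $n\ge2$. Let $T_q$ be the norm one torus of the extension $F(x_1^{1/q},x_2^{1/q})/F$. The group of points $T_q(F)$ contains the scalars $\mu_{q^2}$.

Put $\Gamma=\mu_q^{\,2}$. Over $k_n$ the torus $T_q$ is the twist of
\[\oT_q=\Big\{(z_\gamma)_{\gamma\in\Gamma}:\ \prod_\gamma z_\gamma=1\Big\},\]
where $A=\mu_q^{\,n}$ permutes the coordinates through its projection onto $\Gamma$. In computing \eqref{H} we may replace $A$ by $\Gamma$. For $B\subseteq\Gamma$ a point of $\oT_q^B$ is a family $(z_\delta)_{\delta\in\Gamma/B}$ with $(\prod_\delta z_\delta)^{|B|}=1$, and it lies in the identity component when $\prod_\delta z_\delta=1$. So a scalar $\zeta$ lies in $(\oT_q^B)^\circ$ exactly when $\zeta^{[\Gamma:B]}=1$. The largest cyclic quotient of $\Gamma$ has order $q$, and hence
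\begin{equation}\label{normone}
\oT_q^A=\mu_{q^2},\qquad H(\oT_q)=\mu_q .
\end{equation}

\begin{proposition}\label{kernel}
Let $X$ be a smooth compactification of $T_q$ over $F$. Let $J\subseteq A_0(X)$ be generated by the cycles $[\zeta\xi]-[\zeta]-[\xi]+[1]$ with $\zeta,\xi\in\mu_{q^2}$. Then $J$ has a quotient isomorphic to $(\Z/p)^{q-2}$. It is contained in the kernel of $\rho$, and it is orthogonal to $\Br X$.
\end{proposition}
\begin{proof}
Extend scalars to $k_n$ and apply Proposition \ref{groups}, using Lemma \ref{aniso}(1) and \eqref{normone}. We obtain a homomorphism $\CH_0(X)\to\Fp[\mu_{q^2}/\mu_q]$. It maps $J$ onto the square of the augmentation ideal. Since $\Fp[\mu_{q^2}/\mu_q]\cong\Fp[s]/(s^q)$, this square has dimension $q-2$.

We have $\rho(J)=1$ because $\rho\circ\varphi$ is the identity. Let $\beta\in\Br X$. As $X$ is geometrically rational, $\beta$ dies over an algebraic closure of $F$. By \cite{Sansuc} Lemme 6.9 the map $t\mapsto\beta(t)-\beta(1)$ is then a homomorphism on $T_q(F)$. So $\beta$ vanishes on $J$.
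\end{proof}

\begin{corollary}\label{dichotomy}
Let $F$ be a finitely generated extension of $k$. The map $\varphi$ is bijective for every $F$-torus if and only if $F$ has transcendence degree at most one over $k$. In transcendence degree at least two, the kernel of $\rho$ can have arbitrarily large $p$-rank for every $p$.
\end{corollary}
\begin{proof}
In transcendence degree at most one, $H^1(F',S)=0$ for every torus $S$ over every finite extension $F'$ of $F$. By Theorem \ref{cts}(1) and \eqref{closedpoint} both $T(F)/R$ and $A_0(X)$ are trivial.

Suppose the transcendence degree is $n\ge2$. Choose a smooth $k$-point on a model of $F$, with local parameters $x_1,\ldots,x_n\in F$. Completion at this point embeds $F$ in $k_n$, and Proposition \ref{kernel} applies for all $q$.
\end{proof}

\begin{remark}
Proposition \ref{kernel} also applies to the fraction field of $k[[x_1,x_2]]$ and to $k(x_1)((x_2))$.
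\end{remark}

\subsection{The rational function field in two variables}
Over $k(x_1,x_2)$ there is no analogue of Lemma \ref{aniso}(3) for arbitrary finite extensions. In its place we use the action of a torus by scaling on $x_1$ and $x_2$.

\begin{theorem}\label{plane}
Let $F=k(x_1,x_2)$ and let $T$ be an anisotropic $F$-torus split by $F(x_1^{1/p},x_2^{1/p})$, with smooth compactification $X$. Then
\[T(F)/R\cong\oT^A/H(\oT)\qquad\text{and}\qquad A_0(X)\cong I_p[T(F)/R].\]
\end{theorem}
\begin{proof}
Here $N=p$ and $A=\mu_p^{\,2}$. Take the compactification of Lemma \ref{aniso}(1) and resolve its singularities equivariantly, without changing $\oT$. We get a smooth projective $A$-variety $Y$, and still $Y^A\subset\oT$. We may assume $X=Y^\sharp$.

Let $\mathbb{T}=\Gm^2$ have coordinates $\tau_1,\tau_2$, so that $A\subset\mathbb{T}$. Put $\mathcal{X}=(Y\times\mathbb{T})/A$. The generic fiber of $\mathcal{X}\to\mathbb{T}/A$ is $X$, so restriction gives a surjection $\CH_2(\mathcal{X})\to\CH_0(X)$. The torus $\mathbb{T}$ acts on $\mathcal{X}$ through the second factor, with finite stabilizers. When a connected solvable group acts on a variety, the Chow groups are generated by stable closed subvarieties (\cite{FMSS} Theorem 1). A stable irreducible surface in $\mathcal{X}$ is a single orbit, that is, the image of $\{y\}\times\mathbb{T}$ for some $y\in Y(k)$. Its generic point is a closed point $Q_y$ of $X$ with residue field $K^{A_y}$, where $A_y$ is the stabilizer of $y$. So the points $Q_y$ generate $\CH_0(X)$.

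If $A_y=A$, then $Q_y$ is a point of $\oT^A$. Otherwise $A_y$ is cyclic, so $A_0(X_{F'})=0$ for $F'=K^{A_y}$, and $[Q_y]=[F':F]\cdot[1]$. By Lemma \ref{aniso}(2), $A_0(X)$ is therefore generated by the elements $\varphi(t)$ with $t\in\oT^A/H(\oT)$. It is killed by $p$, as in the proof of Theorem \ref{exact}. The generators with $t\ne1$ are linearly independent over $k_2$ by Theorem \ref{independent}, and hence also over $F$. This gives $A_0(X)\cong I_p[\oT^A/H(\oT)]$.

The homomorphism $\rho$ is surjective and sends $\varphi(t)$ to $t$. So $\oT^A/H(\oT)\to T(F)/R$ is surjective. It is injective because it is injective over $k_2$.
\end{proof}

\subsection{Examples}

\begin{example}[two variables]\label{ex1}
Let $F$ be $k(x_1,x_2)$ or $k_2$, and let $T=T_p$ be the norm one torus of $F(x_1^{1/p},x_2^{1/p})$. By \eqref{normone} and Theorems \ref{independent}, \ref{exact} and \ref{plane},
\[T(F)/R\cong\Z/p,\qquad A_0(X)\cong(\Z/p)^{p-1}.\]
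For $p=2$ the torus has dimension three and the two groups agree, as they must by \cite{Merkurjev}. For odd $p$ and a primitive $p^2$-th root of unity $\zeta$, the cycle $[\zeta]+[\zeta^{-1}]-2[1]$ is a nonzero element of the kernel of $\rho$.

For the $m$-th power of $T_p$ the two groups are $(\Z/p)^m$ and $(\Z/p)^{p^m-1}$. In particular $T_2\times T_2$ is a torus of dimension six over $\C(x,y)$ with four $R$-equivalence classes and $|A_0(X)|=8$.
\end{example}

\begin{example}[dimension five]\label{ex2}
Let $F=k_3$ and $A=\mu_2^{\,3}$. Choose five distinct nontrivial characters $\chi_1,\ldots,\chi_5$ of $A$. They generate the character group. Let $L\subset\Z^5$ consist of the vectors with even coordinate sum, and let $A$ act on the $i$-th coordinate by $\chi_i$. The resulting torus $T$ is anisotropic of dimension five.

Identify the points of finite order in $\oT$ with $\Q^5/L$. The class of $v$ is fixed by $A$ when $v-av\in L$ for all $a\in A$. This means that $w=2v$ is integral and $\prod_i\chi_i^{w_i}=1$. A subgroup $B$ with cyclic quotient has $(\oT^B)^\circ\ne1$ only if $B=\ker\chi_i$ for some $i$. The points of finite order in this subtorus come from the line $\Q e_i$, and the fixed ones come from $\Z e_i$. Hence $H(\oT)=\Z^5/L$, and Theorem \ref{independent} gives
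\[T(F)/R\cong\Big\{w\in(\Z/2)^5:\ \prod_i\chi_i^{w_i}=1\Big\}\cong(\Z/2)^2 .\]
By the same theorem $A_0(X)/2$ has dimension at least three. So the theorem of \cite{Merkurjev} does not extend to tori of dimension five.
\end{example}

\end{document}
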